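\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\jj}{\mathsf{j}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mean}{\operatorname{mean}}
\newcommand{\Proof}{\noindent{\bf Proof.} }
\newcommand{\QED}{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\LARGE Nonlinear instability of periodic waves for\\[1ex]
non-cubic nonlinear Schr\"odinger equations}
\end{center}
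\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider the nonlinear Schr\"odinger equation on the line with any analytic nonlinearity other than the cubic one. We prove that all periodic waves outside a proper analytic subset of the parameter domain are nonlinearly unstable under localized perturbations, even if their phase and position may be modulated in space. If such a wave is linearly stable, arbitrarily small smooth perturbations deform it by a fixed amount on an interval of two periods. In the defocusing case this happens for an open set of waves which are orbitally stable under co-periodic perturbations. The instability comes from an explosive resonance between three long Bloch waves, which we detect in Whitham's averaged Lagrangian and follow up to amplitudes of order one.
\end{abstract}

\noindent{\bf Keywords:} Nonlinear Schr\"odinger equation, periodic waves, localized perturbations, three-wave resonance

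\section{Introduction}

The subject of this paper is the nonlinear Schr\"odinger (NLS) equation
\begin{equation}\label{nls}
 \ii U_t+U_{xx}=f(|U|^2)U,\qquad x\in\R,\quad U(x,t)\in\C .
\end{equation}
Throughout, \emph{$f$ is real analytic on $(0,\infty)$, continuous at $0$, and not affine}. This covers the focusing and defocusing powers $f(\rho)=\pm\rho^a$ with $a>0$, $a\ne1$, as well as the cubic-quintic and saturable models. Among such analytic nonlinearities, only the linear equation and the integrable cubic one are left out.

Eq.~\eqref{nls} is invariant under phase rotations, translations, reflection and Galilean boosts. After a boost, a periodic travelling wave takes the form $U=\ee^{-\ii\omega t}W(x)$, where
\begin{equation}\label{profile}
 W''+\omega W=f(|W|^2)W
\end{equation}
and $\rho=|W|^2$ is nonconstant and periodic, with minimal period $T$. The quantity $J=\operatorname{Im}(\overline WW')$ is constant. We leave aside the waves with real profile ($J=0$), which have codimension one, and we assume $J>0$ by reflection. Up to symmetries, the wave is then determined by $(\rho_1,\rho_2,J)$, where $\rho_1=\min\rho$ and $\rho_2=\max\rho$. These parameters fill a connected open set $D\subset\R^3$, see Section~\ref{s2}.

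Gallay and H\u{a}r\u{a}gu\c{s} \cite{GH} proved that the periodic waves of the defocusing cubic equation are orbitally stable under co-periodic perturbations, that is, those with the same period and Floquet multiplier. They left open the question of non-periodic perturbations. For that equation, integrability gives spectral stability on the line and orbital stability under subharmonic perturbations \cite{BDN,GP}. For general $f$, co-periodic stability and the spectrum near the origin are studied in \cite{LBJM,AR}. Spectral instability is known to imply nonlinear instability for many dispersive equations \cite{JLL}. For spectrally stable waves under localized perturbations, the closest result is that of Bukieda and de Rijk \cite{BdR}. They prove nonlinear stability of the cnoidal waves of the Korteweg--de Vries equation, using a higher conserved quantity with nonnegative second variation. We know of no published result, positive or negative, for the spectrally stable periodic waves of a non-cubic equation \eqref{nls}.

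We show that the answer is negative for all these equations. A localized perturbation can shift the wave differently in different regions, so a meaningful notion of instability must allow for modulations \cite{JNRZ,BdR}. We therefore set $I_n=(nT,(n+2)T)$ and use the local distances
\[
 d_n(U)=\inf_{\varphi,\psi\in\R}\|U-\ee^{\ii\varphi}W(\cdot+\psi)\|_{H^1(I_n)},\qquad n\in\Z .
\]
Let $\dot d_n(V)$ be the distance in $H^1(I_n)$ from $V$ to the real span of $W'$ and $\ii W$. We call the wave \emph{linearly stable} if there are $m$ and $C$ such that every solution $\ee^{-\ii\omega t}V$ of the linearized equation satisfies
\begin{equation}\label{linstab}
 \|\dot d(V(t))\|_{\ell^2}\le C\|V(0)\|_{H^m(\R)},\qquad t\ge0 .
\end{equation}

\begin{Theorem}\label{th1}{\rm (Generic instability)}\\
There is an analytic function on $D$, not identically zero, whose zero set $\Sigma$ has the following property. For every wave in $D\setminus\Sigma$ there exists $\eta>0$ such that, for all $m\ge1$ and $\varepsilon>0$, some solution of \eqref{nls} with
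\begin{equation}\label{data}
 U(0)-W\in C_c^\infty(\R),\qquad \|U(0)-W\|_{H^m(\R)}\le\varepsilon
\end{equation}
satisfies $\|d(U(t))\|_{\ell^2}\ge\eta$ at some time $t>0$.
\end{Theorem}

\begin{Theorem}\label{th2}{\rm (Local instability of linearly stable waves)}\\
Let a wave in $D\setminus\Sigma$ be linearly stable, and let $\delta>0$. There exists $\eta>0$ such that, for all $m\ge1$ and all sufficiently small $\varepsilon>0$, some solution with \eqref{data} satisfies
\[
 \sup_{n\in\Z}d_n(U(t))\ge\eta\qquad\text{at some time }0<t\le\varepsilon^{-2-\delta}.
\]
\end{Theorem}

\begin{Theorem}\label{th3}{\rm (The defocusing case)}\\
If $f'>0$ on $(0,\infty)$, a nonempty open subset of $D\setminus\Sigma$ consists of waves which are linearly stable, and orbitally stable under co-periodic perturbations.
\end{Theorem}

\noindent{\bf Remarks}\\
{\bf 1.} If $U=\ee^{\ii\varphi(x)}W(x+\psi(x))+z(x)$, Poincar\'e's inequality on each $I_n$ gives $\|d(U)\|_{\ell^2}\lesssim\|z\|_{H^1}+\|\varphi'\|_{L^2}+\|\psi'\|_{L^2}$ when the right-hand side is small. Thus Theorem~\ref{th1} excludes modulational stability in the sense of \cite{BdR}. Theorem~\ref{th2} also excludes the weaker local orbital stability considered there.\\[1mm]
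{\bf 2.} The set $\Sigma$ is closed, nowhere dense and of measure zero. Theorem~\ref{th1} involves no spectral assumption, no smallness of the wave, and no sign condition on $f'$. We make no claim about the waves in $\Sigma$, or those with $J=0$.

\medskip
In Section~\ref{s2} we show that certain third derivatives of the averaged Lagrangian are nonzero outside $\Sigma$. In Section~\ref{s3} we prove that linear stability itself forces a sign pattern on the long Bloch waves, which makes one of their resonant triads explosive. Section~\ref{s4} contains the proofs of Theorems~\ref{th1} and \ref{th2}, and Section~\ref{s5} that of Theorem~\ref{th3}.

Several ideas are borrowed. Explosive triads of positive and negative energy modes are classical in plasma physics \cite{CRS}. Resonant interactions in hyperbolic systems are studied in \cite{MR}, and the link between vanishing resonant coefficients and integrability in \cite{ZS}. The relation between small Bloch eigenvalues and Whitham's speeds is known \cite{BNR,AR}; we derive it again because we also need its cubic counterpart. Our use of high-order approximate solutions follows Grenier \cite{Gr}, and their form is modelled on Fuchsian expansions near a blow-up curve \cite{Ki}.

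\section{Properties of the periodic waves}\label{s2}

Let $F'=f$. Besides $J$, Eq.~\eqref{profile} conserves $E=\frac12(|W'|^2+\omega\rho-F(\rho))$. Hence $\rho'^2=4\Theta(\rho)$, where $\Theta(\rho)=\rho F(\rho)+2E\rho-\omega\rho^2-J^2$. Given $0<\rho_1<\rho_2$ and $J>0$, exactly one pair $(\omega,E)$ makes $\Theta$ vanish at $\rho_1$ and $\rho_2$. In terms of divided differences we then have
\[
 \Theta(\rho)=(\rho-\rho_1)(\rho_2-\rho)\Big(\frac{J^2}{\rho_1\rho_2}-\rho\,F[\rho_1,\rho,\rho_2]\Big).
\]
The domain $D$ is the set where the last factor is positive on $[\rho_1,\rho_2]$. It is the region above the graph of a continuous function of $(\rho_1,\rho_2)$, so it is open and connected. Moreover $(\omega,E,J)$ are local analytic coordinates on $D$.

We normalize $W(0)=\sqrt{\rho_1}$. Then $W(-x)=\overline{W(x)}$, and $\rho'$ vanishes only at the multiples of $T/2$. Let $\Phi=\int_0^TJ\rho^{-1}dx$ and $p=\Phi/T$, so that $W=\ee^{\ii px}Q(x)$ with $Q$ of period $T$. The functions $T$, $\Phi$ and
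\[
 \Delta=T_E\Phi_J-T_J\Phi_E\qquad(\omega\text{ fixed})
\]
are analytic on $D$. The following observation is taken from \cite{GH}.

\begin{Lemma}\label{kernel}
If $\Delta\ne0$, the solutions $V$ of the linearization of \eqref{profile} such that $V(x+T)=\ee^{\ii\Phi}V(x)$ are the real combinations of $W'$ and $\ii W$.
\end{Lemma}

\Proof The functions $W',\ii W,\partial_EW,\partial_JW$ form a basis of solutions. A combination $\delta W$ of the last two satisfies $\ee^{-\ii\Phi}\delta W(x+T)-\delta W(x)=\delta\Phi\,\ii W-\delta T\,W'$. This vanishes only if $\delta T=\delta\Phi=0$. \QED

Assume $\Delta\neq0$. A nearby wave with parameters $(T',p',\omega')$, boosted to speed $c_0$, can be written
\begin{equation}\label{family}
 U=\ee^{\ii(px-\omega t+\varphi)}Q_\zeta(x+\psi).
\end{equation}
Here $Q_\zeta$ is $T$-periodic, and $\chi=(\psi,\varphi)$ is a linear function of $(x,t)$ whose gradient $\zeta=(\chi_x,\chi_t)\in\R^4$ is given by
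\[
 \psi_x=\frac T{T'}-1,\quad \psi_t=-\frac{c_0T}{T'},\quad
 \varphi_x=p'-p+\frac{c_0}2,\quad \varphi_t=\omega-\omega'-p'c_0-\frac{c_0^2}4 .
\]
The Jacobian of $\zeta$ with respect to $(\rho_1',\rho_2',J',c_0)$ at the original wave is $\Delta$ times a nonvanishing analytic function. So $\zeta$ is a local coordinate. Whitham's \emph{averaged Lagrangian} $L(\zeta)$ is the mean value of
\[
 -\operatorname{Im}(\overline UU_t)-|U_x|^2-F(|U|^2)
\]
on the solution \eqref{family}. Its derivatives $L''$, $L'''$ at $\zeta=0$ are analytic functions on $D$ divided by powers of $\Delta$.

For $c\in\C$ and $e\in\C^2$ let $r(c,e)=(e,-ce)$. We define a symmetric $2\times2$ matrix $M(c)$, quadratic in $c$ with real coefficients, by
\[
 e'\cdot M(c)e=-\tfrac12L''\big(r(c,e),r(c,e')\big).
\]
If $c_j$ is a simple root of $\det M$, let $e_j$ span the kernel of $M(c_j)$, with $e_j$ real if $c_j$ is, and let $r_j=r(c_j,e_j)$. We call the wave \emph{regular} if
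\begin{enumerate}
\item[(a)] $\Delta\ne0$;
\item[(b)] $\det M$ has degree four, with four distinct roots $c_j$ whose cross-ratio is not $-1$, $2$ or $\frac12$;
\item[(c)] $\Gamma_{ijk}:=L'''(r_i,r_j,r_k)\neq0$ for all distinct $i,j,k$.
\end{enumerate}
The $c_j$ are the characteristic speeds of Whitham's system. The $\Gamma_{ijk}$ are the obstructions to the existence of Riemann invariants, so (c) fails for the cubic equation.

\begin{Proposition}\label{generic}
The non-regular waves form the zero set $\Sigma$ of an analytic function on $D$ which is not identically zero.
\end{Proposition}

\Proof The adjugate of $M(c_j)$ is a nonzero multiple of $e_j\otimes e_j$. Hence, up to a nonzero factor, $\Gamma_{ijk}^2$ is a polynomial in $c_i,c_j,c_k$ and the entries of $L'',L'''$. Taking the product over all triples, we see that (c), like the conditions on the roots in (b), expresses the non-vanishing of a symmetric polynomial in the roots. Multiply these polynomials together, and then by high powers of $\Delta$ and of the coefficient of $c^4$ in $\det M$. This gives an analytic function on $D$ which vanishes exactly at the non-regular waves. It remains to exhibit one regular wave.

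\smallskip\noindent\emph{Short waves.} We look for solutions
\[
 U=\sum_{n\in\Z}u_n\ee^{\ii((1-n)\theta_++n\theta_-)},\qquad\theta_\pm=k_\pm x-\omega_\pm t,
\]
with $K=k_+-k_-$ large. Set $N_+=\sum(1-n)|u_n|^2$ and $N_-=\sum n|u_n|^2$. The mean Lagrangian is $\omega_+N_++\omega_-N_--\mathcal H$, where
\[
 \mathcal H=N_+k_+^2+N_-k_-^2+K^2\sum n(n-1)|u_n|^2+\mean F(|U|^2).
\]
Fix $N_+>N_->0$. We use the two symmetries to make $u_0,u_1$ positive, and solve the two constraints for them. As a function of the remaining coefficients in $H^1$, $K^{-2}\mathcal H$ is then a constant, plus a positive definite quadratic form, plus $K^{-2}$ times an analytic function. The implicit function theorem gives a nondegenerate local minimum, analytic in $(N_+,N_-,K^{-2})$. Its value is
\[
 h(N,k)=N_+k_+^2+N_-k_-^2+g(N)+O(K^{-2}),\qquad
 g(N)=\mean_\theta F\big(|\sqrt{N_+}+\sqrt{N_-}\,\ee^{\ii\theta}|^2\big),
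\]
where the remainder is analytic in $(N,K^{-2})$. With $\omega_\pm=\partial h/\partial N_\pm$ we obtain a solution of \eqref{nls}. The condition $\omega_+=\omega_-$ determines $k_++k_-=O(K^{-1})$. It yields a wave in $D$ with $T=2\pi/K$, $p=k_+$ and $J\sim\frac K2(N_+-N_-)$.

We write $g_{++}$ for $\partial^2g/\partial N_+^2$, and so on. Suppose that
\begin{equation}\label{five}
 g_{++}\,g_{--}\,(g_{++}g_{--}-g_{+-}^2)\,g_{++-}\,g_{+--}\neq0 .
\end{equation}
For large $K$ the map $(N,k)\mapsto(\omega,k)$ is then locally invertible. The parameters $(\omega_\pm,k_\pm)$ are an invertible affine function of $\zeta$, so the wave can be chosen as a smooth function of $\zeta$. This forces $\Delta\ne0$.

Now $L$ is the stationary value in $N$ of $\omega\cdot N-h(N,k)$, so $L_\omega=N$ and $L_k=-h_k$. Therefore $c$ is a root of $\det M$ if and only if the system
\begin{equation}\label{whitham}
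 c\,\delta N=\delta(h_k),\qquad c\,\delta k=\delta(h_N)
\end{equation}
has a nonzero solution $X=(\delta N,\delta k)$. The third derivative of a stationary value is the third derivative of the function along the first variations. As $\omega\cdot N$ is quadratic, this gives $\Gamma_{ijk}=-h'''(X_i,X_j,X_k)$.

Up to coefficients $O(K^{-1})$, system \eqref{whitham} reads
\[
 (c\mp K)\delta N_\pm=2N_\pm\delta k_\pm,\qquad
 (c\mp K)\delta k_\pm=g_{\pm+}\delta N_++g_{\pm-}\delta N_- .
\]
For each sign there are thus two roots
\begin{equation}\label{speeds}
 c=\pm K+\lambda+o(1),\qquad\lambda^2=2N_\pm g_{\pm\pm}\ne0 .
\end{equation}
The corresponding vectors $X$ converge to the vector with $\delta N_\pm=1$, $\delta k_\pm=\lambda/(2N_\pm)$ and $\delta N_\mp=\delta k_\mp=0$. The cross-ratio tends to one of the degenerate values $0,1,\infty$, so (b) holds. Every triple contains both signs, so the terms $N_\pm k_\pm^2$ do not contribute to $\Gamma_{ijk}$ in the limit. Hence $\Gamma_{ijk}$ tends to $-g_{++-}$ or to $-g_{+--}$, and (c) holds for large $K$.

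\smallskip\noindent\emph{Verification of \eqref{five}.} With $\rho=N_+$ and $y(\rho)=\rho^2f'(\rho)$, Taylor expansion gives
\[
 g=F(\rho)+N_-(\rho f)'+\tfrac14N_-^2\,y''+O(N_-^3).
\]
At $N_-=0$ the five factors in \eqref{five} are therefore
\begin{equation}\label{factors}
 \frac y{\rho^2},\qquad\frac{y''}2,\qquad\frac{yy''-2y'^2}{2\rho^2},\qquad\Big(\frac{y'}\rho\Big)',\qquad\frac{y'''}2 .
\end{equation}
If one of them vanishes identically, $y$ is a polynomial of degree at most two or the reciprocal of an affine function. But $\int_0y\rho^{-2}d\rho$ converges, because $f$ is continuous at $0$. This leaves only $y=\mathrm{const}\cdot\rho^2$, which means that $f$ is affine. By analyticity, \eqref{five} holds for all $N_+$ outside a discrete set when $N_->0$ is small enough. \QED

\section{Linear stability and resonances}\label{s3}

From now on the wave is regular. We identify $\C$ with $\R^2$ and write $\jj$ for the rotation by $\pi/2$, keeping $\ii$ for Fourier analysis. With $U=\ee^{(px-\omega t)\jj}u$, Eq.~\eqref{nls} becomes
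\begin{equation}\label{ueq}
 \jj u_t=G(u):=-(\partial_x+p\jj)^2u+(f(|u|^2)-\omega)u .
\end{equation}
The Sobolev norms of $U$ and $u$ are equivalent, and we do not distinguish them. Let $H=G'(Q)$, $G''=G''(Q)$ and $\cA=-\jj H$. The trilinear form $G''(v,v')\cdot v''$ is symmetric.

The Bloch operators $H_\xi=\ee^{-\ii\xi x}H\ee^{\ii\xi x}$ act on $T$-periodic functions with values in $\C^2$, with the mean Hermitian product $\langle\cdot,\cdot\rangle$. The matrix $S=-\ii\jj$ is Hermitian and $S^2=1$. We set $B_\xi=SH_\xi$, so that $\ee^{t\cA}$ has fibres $\ee^{-\ii tB_\xi}$. A mode $\ee^{\ii(\xi x-\Omega t)}v$ solves the linearized equation if and only if $(H_\xi-\Omega S)v=0$. Its \emph{energy} is $\langle H_\xi v,v\rangle=\Omega\langle Sv,v\rangle$. The spectrum of $B_\xi$ is symmetric about the real axis, since $B_\xi^*=SB_\xi S$. Complex conjugation transforms $B_\xi$ into $-B_{-\xi}$.

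For $e=(\psi,\varphi)$ put $Ze=\psi Q'+\varphi\jj Q$, and denote the range of this map by $Z$ too. Lemma~\ref{kernel} gives $\ker H_0=Z$, and one checks that $\langle SZ,Z\rangle=0$. Let $\dot Q=\partial_\zeta Q_\zeta|_{\zeta=0}$. Differentiating \eqref{family} gives
\begin{equation}\label{dotQ}
 H_0\dot Q\zeta=\jj Z\chi_t+2(\partial_x+p\jj)Z\chi_x,\qquad\zeta=(\chi_x,\chi_t).
\end{equation}

\begin{Lemma}\label{energy}
i) For $\xi\notin\frac{2\pi}T\Z$, $H_\xi$ is invertible and has exactly two negative eigenvalues.\\
ii) An eigenvector of $B_0$ with real nonzero eigenvalue has positive energy.
\end{Lemma}

\Proof Write $\ee^{\ii\xi x}v=\alpha Q+b\,\jj Q$ with scalar Bloch functions $\alpha,b$. An integration by parts gives
\[
 \langle H_\xi v,v\rangle=\mean\big(\rho\,|b'+2J\alpha/\rho|^2\big)+\langle\Lambda\alpha,\alpha\rangle,\qquad
 \Lambda=-\partial_x\rho\,\partial_x+2\rho^2f'(\rho)-\frac{4J^2}\rho .
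\]
The kernel element $W'$ corresponds to $\alpha=\rho'/2\rho$, $b=J/\rho$, for which the square vanishes. So $\Lambda(\rho'/\rho)=0$. As $\rho'$ has two zeros per period, $0$ is the second or third periodic eigenvalue of $\Lambda$. By Floquet theory \cite{Ea}, $\Lambda$ has exactly two negative eigenvalues and no kernel for every nontrivial Floquet multiplier. For such multipliers $b'$ is an arbitrary Bloch function, which proves i).

The involution $(v_1,v_2)(x)\mapsto(v_1,-v_2)(-x)$ commutes with $H_0$ and anticommutes with $S$. Split $v=v_s+v_a$ into its symmetric and antisymmetric parts. For $v_a$ the function $\alpha$ is odd, and $\rho'/\rho$ is the Dirichlet ground state of $\Lambda$ on $(0,T/2)$. So $H_0\ge0$ on antisymmetric functions. The eigenvalue equation reads $H_0v_s=\Omega Sv_a$, $H_0v_a=\Omega Sv_s$. Hence $\langle H_0v,v\rangle=2\langle H_0v_a,v_a\rangle\ge0$. Equality implies $H_0v_a=0$, then $v_s=0$, then $v_a=0$. \QED

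We next relate long Bloch waves to $L$. Given $q,\Omega\in\R^d$, put $d_x=q\cdot\partial_\vartheta$ and $d_t=-\Omega\cdot\partial_\vartheta$. For functions $u(y,\vartheta)$ on $(\R/T\Z)\times\T^d$, consider the action
\[
 \cS(u)=\mean\big(\jj d_tu\cdot u+\omega|u|^2-|(\partial_y+d_x+p\jj)u|^2-F(|u|^2)\big).
\]
At its critical point $Q$ we have $\cS''=-2\cL$ and $\cS'''=-2G''$. Here $\cL$ acts on the Fourier mode $\ee^{\ii\mm\cdot\vartheta}$ as
\[
 \cL_\mm=H_{\mm\cdot q}-(\mm\cdot\Omega)S .
\]
For trigonometric polynomials $\chi(\vartheta)=(\psi,\varphi)$ and $z(y,\vartheta)$, we set $d\chi=(d_x\chi,d_t\chi)$ and
\[
 \Xi(\chi,z)=\ee^{\varphi\jj}(Q_{d\chi}+z)(y+\psi,\vartheta).
\]
The differential of $\Xi$ at the origin is $Z\chi+\dot Q\,d\chi+z$.

\begin{Lemma}\label{action}
Let $(q,\Omega)=O(\nu)$, $\chi=O(1)$ and $z=O(\nu^2)$, the trigonometric degrees being fixed. For $n\geq 1$, the terms of degree $n$ in $(\chi,z)$ of the Taylor series of $\cS\circ\Xi$ and of $\mean_\vartheta L(d\chi)$ differ by $O(\nu^{n+1})$.
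\end{Lemma}

\Proof Shift $y$ by $\psi(\vartheta)$ in the integral. Then $\cS\circ\Xi$ is the action of $Q_{d\chi}+z$, with $d_x$ replaced by $d_x+(d_x\psi)\partial_y+(d_x\varphi)\jj$, and likewise for $d_t$. So $\chi$ enters only through $d\chi=O(\nu)$, and every term of degree $n$ is $O(\nu^n)$. It is $O(\nu^{n+1})$ if it contains $z$ or a $\vartheta$-derivative of $Q_{d\chi}$. The remaining terms are those of $\mean_\vartheta L(d\chi)$. \QED

\begin{Proposition}\label{soft}
For small $\xi$, the spectrum of $B_\xi$ near $0$ consists of four analytic eigenvalues $\Omega_j(\xi)=c_j\xi+O(\xi^2)$, with analytic eigenvectors $v_j(\xi)=Ze_j+O(\xi)$. If all $c_j$ are real, so are the $\Omega_j$, and
\[
 \langle Sv_j,v_j\rangle=b_j\xi+O(\xi^2),
\]
where two of the $b_j$ are positive and two are negative.
\end{Proposition}

\Proof Let $v^1e=Ze+\ii\dot Q(\xi e,-\Omega e)$. By \eqref{dotQ}, $(H_\xi-\Omega S)v^1e=O(|\xi|^2+|\Omega|^2)$. We perform a Lyapunov--Schmidt reduction with
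\begin{equation}\label{LS}
 v=v^1e+z,\qquad z\perp Z,\qquad z=O(|\xi|^2+|\Omega|^2).
\end{equation}
The reduced $2\times2$ matrix $\mathcal M(\xi,\Omega)$ is analytic, and Hermitian for real arguments. It agrees with $\langle(H_\xi-\Omega S)v^1e,v^1e'\rangle$ up to fourth order. Lemma~\ref{action} with $n=2$ shows that its Taylor series starts with $\xi^2M(\Omega/\xi)$.

By (b), $\det\mathcal M(0,\Omega)$ vanishes to order exactly four. The implicit function theorem applied to $\xi^{-2}\mathcal M(\xi,c\xi)$ gives the four branches, and their reality. Differentiating in $\Omega$ gives $b_j=-e_j\cdot M'(c_j)e_j$, which is nonzero because $c_j$ is simple. As $c$ crosses $c_j$, one eigenvalue of $M(c)$ crosses $0$, in the direction given by $-b_j$. Since $M(c)$ has the same inertia at $c=\pm\infty$, the signs of the $b_j$ sum to zero. \QED

Fix a small $\xi_0>0$. For $|\xi|\le\xi_0$ let $\Pi_\xi$ be the spectral projection for these four eigenvalues. Put $\Pi_\xi=0$ for $\xi_0<|\xi|\le\pi/T$. We write the Bloch decomposition as $v(x)=\int_{|\xi|\le\pi/T}\ee^{\ii\xi x}\check v(\xi,x)\,d\xi$. Let $ZP_0$ be the orthogonal projection onto $Z$, and define
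\[
 Pv(x)=\int_{|\xi|\le\pi/T}\ee^{\ii\xi x}P_0\check v(\xi)\,d\xi,\qquad
 |v|_*=\|\partial_xPv\|_{L^2}+\|v-ZPv\|_{L^2}.
\]
Thus $Pv$ is a band-limited modulation, and $|v|_*$ controls only its derivative. Since $P_0B_\xi$ is bounded on $L^2$, smooth in $\xi$, and vanishes on $Z$ when $\xi=0$, we have
\begin{equation}\label{PA}
 \|P\cA v\|_{L^2}\lesssim|v|_* .
\end{equation}

\begin{Proposition}\label{linear}
The wave is linearly stable if and only if all $c_j$ are real and $\ee^{-\ii tB_\xi}(1-\Pi_\xi)$ is bounded on $H^1$, uniformly in $\xi$ and $t\ge0$. In that case all $B_\xi$ have real spectrum, and
\begin{equation}\label{star}
 |\ee^{t\cA}v|_*\le C|v|_*,\qquad t\ge0 .
\end{equation}
\end{Proposition}

\Proof Let $n_\xi(v)$ be the distance in $H^1(0,2T)$ from $\ee^{\ii\xi x}v$ to $Z$. By Parseval's identity, $\|\dot d(v)\|_{\ell^2}^2$ is a constant times $\int n_\xi(\check v(\xi))^2d\xi$. So \eqref{linstab} is equivalent to
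\begin{equation}\label{fibre}
 n_\xi(\ee^{-\ii tB_\xi}v)\lesssim\|v\|_{H^m}\qquad\text{for all }\xi\text{ and }t\ge0 .
\end{equation}
Comparing the two cells of $(0,2T)$ gives $n_\xi(v)\gtrsim|\xi|\,\|v\|_{H^1}$. Moreover $n_\xi(v)\gtrsim\dist_{H^1}(v,Z)-C|\xi|\,\|v\|_{H^1}$, and $Z\subset\operatorname{ran}\Pi_0$. Thus $n_\xi$ is uniformly equivalent to the $H^1$ norm on $\ker\Pi_\xi$.

Assume \eqref{fibre}. For $\xi\neq0$ there is no growing mode, so the spectrum is real. By continuity the same holds at $\xi=0$, and the $c_j$ are real. Also $\ee^{-\ii tB_\xi}(1-\Pi_\xi)$ is uniformly bounded from $H^m$ to $H^1$. It commutes with $(B_\xi-\ii\lambda)^{-1}$, which for large $\lambda$ is an isomorphism gaining two derivatives. Hence it is bounded from $H^1$ to some $H^{-m'}$. Conservation of $\langle H_\xi v,v\rangle$ gives
\[
 \|v(t)\|_{H^1}\lesssim\|v(0)\|_{H^1}+\|v(t)\|_{L^2},
\]
and interpolating the last term yields the bound on $H^1$.

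Assume now this bound and the reality of the $c_j$. The resolvent transfers the bound to $H^{-1}$, and interpolation then gives it on $L^2$. In either $L^2$ or $H^1$, put $|v|_\xi=|\xi|\,\|v\|+\dist(v,Z)$. For $0<|\xi|\le\xi_0$ write $\Pi_\xi v=\sum a_jv_j(\xi)$. We claim that
\begin{equation}\label{equiv}
 |v|_\xi\asymp|\xi|\,|a|+\|(1-\Pi_\xi)v\| .
\end{equation}
The upper bound follows from $v_j=Ze_j+O(\xi)$. For the lower bound, note that $(1-\Pi_\xi)Z=O(\xi)$ and $a_j=\langle Sv,v_j\rangle/\langle Sv_j,v_j\rangle$. The numerator is $O(|v|_\xi)$ because $\langle SZ,Z\rangle=0$, and the denominator has size $|\xi|$.

The flow preserves each $|a_j|$, so it is uniformly bounded for $|\cdot|_\xi$. In $H^1$ this gives \eqref{fibre}, since $n_\xi\lesssim|\cdot|_\xi$. In $L^2$ it gives \eqref{star}, since $|v|_*^2\asymp\int|\check v(\xi)|_\xi^2\,d\xi$. \QED

The next result is the reason why linear stability leads to an explosion. The count of negative directions is in the spirit of \cite{HK}.

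\begin{Proposition}\label{signs}
If the wave is linearly stable, the roots can be numbered so that $c_1<c_2<c_3$ and $b_1,-b_2,b_3$ have the same sign.
\end{Proposition}

\Proof An eigenvector of $B_\xi$ with nonpositive energy satisfies $\|v\|_{H^1}\lesssim\|v\|_{L^2}$. Since $\Omega\|v\|_{L^2}^2=\langle H_\xi v,Sv\rangle$, its eigenvalue satisfies $|\Omega|\le C_0$, with $C_0$ uniform for bounded $\xi$. Eigenvalues beyond $C_0$ thus have positive definite eigenspaces, hence no Jordan chains.

Let $0<\xi<2\pi/T$. The spectrum of $B_\xi$ is real and does not contain $0$. Let $n_\pm(\xi)$ be the negative index of the form $H_\xi$ on the spectral subspace for $0<\pm\Omega<C_1$, where $C_1>C_0$ and $\pm C_1$ are not eigenvalues. These numbers do not depend on $C_1$. The spectral decomposition is $H_\xi$-orthogonal, so the form is nondegenerate on these subspaces. Hence $n_\pm$ are locally constant, and therefore constant on $(0,2\pi/T)$. Complex conjugation gives $n_+(\xi)=n_-(2\pi/T-\xi)$, so $n_+=n_-$.

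Pontryagin's theorem \cite{Bo} states that a bounded self-adjoint operator, in a Pontryagin space with finite positive number of negative squares, has a nonpositive eigenvector. Apply it to $B_\xi^{-1}$, with the form $H_\xi$ on $H^1$, restricted to the spectral subspace for $|\Omega|>C_1$. It shows that the form is positive there. By Lemma~\ref{energy} i) we get $n_++n_-=2$, so $n_+=n_-=1$.

Now take $\xi>0$ small. All eigenvectors in $\ker\Pi_\xi$ have positive energy. Otherwise, by the bounds above, a sequence of them would converge to an eigenvector contradicting Lemma~\ref{energy} ii). The energy of $v_j$ has the sign of $b_j\Omega_j$. So exactly one index has $\Omega_j>0>b_j$, and exactly one has $\Omega_j<0<b_j$. As two of the $b_j$ have each sign, the other two indices have $\Omega_j,b_j>0$ and $\Omega_j,b_j<0$ respectively.

Ordered by increasing $\Omega_j$, or equivalently by increasing $c_j$, the signs of the $b_j$ thus form a sequence $(\sigma,-\sigma,\sigma',-\sigma')$. It contains the subsequence $(\sigma,-\sigma,\sigma)$. \QED

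Let $\mm_1=(1,0)$, $\mm_2=(0,1)$ and $\mm_3=(-1,-1)$.

\begin{Proposition}\label{triad}
If the wave is linearly stable, there are $q,\Omega\in\R^2$ and $\varsigma=\pm1$ with the following properties.
\begin{enumerate}
\item[i)] For $j=1,2,3$, the kernel of $\cL_{\mm_j}$ is spanned by one vector $v_j$, with $\langle Sv_j,v_j\rangle=\varsigma$. Moreover $\gamma:=\mean\big(G''(v_1,v_2)\cdot v_3\big)\neq0$.
\item[ii)] $\cL_\mm$ is invertible for all $\mm\in\Z^2\setminus\{0,\pm\mm_1,\pm\mm_2,\pm\mm_3\}$, except possibly for one pair $\pm\mm_4$. In that case $\ker\cL_{\mm_4}$ is spanned by one vector $v_4$ with $\langle Sv_4,v_4\rangle\ne0$, and $\mm_4\neq\pm\mm_i\pm\mm_j$ for $i,j\le3$.
\end{enumerate}
\end{Proposition}

\Proof By the implicit function theorem, the equations $\sum_1^3q_j=0$, $\sum_1^3\Omega_j(q_j)=0$ have an analytic curve of solutions
\[
 (q_1,q_2,q_3)=\nu\,(c_2-c_3,\;c_3-c_1,\;c_1-c_2)+O(\nu^2).
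\]
Take $q=(q_1,q_2)$, $\Omega=(\Omega_1(q_1),\Omega_2(q_2))$ and $v_j=v_j(q_j)$. The signs of the $q_j$ alternate. By Proposition~\ref{signs}, the three numbers $\langle Sv_j,v_j\rangle\sim b_jq_j$ therefore have the same sign.

The functions $v_j\ee^{\ii\mm_j\cdot\vartheta}$ lie in the kernel of $\cS''$. So $\cS'''$, evaluated on them, equals the third derivative of $\cS\circ\Xi$ in the corresponding directions $(\chi,z)$. By \eqref{LS} these have $z=O(\nu^2)$ and $d\chi=(\ii q_jr_j+O(\nu^2))\ee^{\ii\mm_j\cdot\vartheta}$. Lemma~\ref{action} with $n=3$ gives
\[
 -2\gamma=-\ii\,q_1q_2q_3\,\Gamma_{123}+O(\nu^4).
\]
This is nonzero for small $\nu\ne0$, by (c). Rescaling the $v_j$, we obtain i).

Before proving ii), we note that no $\Omega_l$ is linear. If $\Omega_l(\xi)=c\xi$, the analytic Fredholm theorem shows that $H_\xi-c\xi S$ has a kernel for every real $\xi$. For $c=0$ this contradicts Lemma~\ref{energy}. For $c\ne0$, the spectrum of $B_0$ would contain $(2\pi c/T)\Z$. But $B_0$ is a bounded perturbation of the self-adjoint operator $-S(\partial_x+p\jj)^2$, whose spectrum has arbitrarily long gaps.

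Fix $\mm=(m',m'')\ne0$. By the analytic Fredholm theorem, either $\cL_\mm$ is invertible for all $\nu$ outside a discrete set, or it is never invertible. In the second case $\mm\cdot\Omega=\Omega_l(\mm\cdot q)$ for some $l$ and all small $\nu$. At first order in $\nu$ this gives
\begin{equation}\label{line}
 m'(c_2-c_3)(c_1-c_l)=m''(c_1-c_3)(c_2-c_l).
\end{equation}
Also $\mm\cdot q$ has nonzero derivative at $\nu=0$, because $c_1\neq c_2$. For each $l$, \eqref{line} defines a line. If $\mm$ and $\lambda\mm$ both resonate with $\Omega_l$, then $\Omega_l(\lambda\xi)=\lambda\Omega_l(\xi)$. This forces $\lambda=\pm1$, since $\Omega_l$ is not linear.

So each $l$ accounts for at most one pair. For $l\le3$ that pair is $\pm\mm_l$. For $l=4$, the quotient $m'/m''$ is the cross-ratio of the $c_j$, which by (b) is none of $0,1,\infty,-1,2,\frac12$. Hence $\mm_4\ne\pm\mm_i\pm\mm_j$. It remains to choose $\nu$ outside a countable set, and so small that Proposition~\ref{soft} applies also at $\mm_4\cdot q$. \QED

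\section{Nonlinear instability}\label{s4}

We replace $f$ by a smooth compactly supported function equal to $f$ near $[\rho_1,\rho_2]$. Then \eqref{ueq} is globally well-posed in $Q+H^m(\R)$ for all $m\ge1$. If $\eta$ is small, this modification does not affect a solution until the first time when $\sup_nd_n=\eta$. So it suffices to prove the theorems for the modified equation.

The orbit of $Q$ is a smooth compact surface in $H^1(I_n)$, with tangent plane $Z$ at $Q$. Hence
\begin{equation}\label{tangent}
 d_n(Q+v)=\dot d_n(v)+O(\|v\|^2_{H^1(I_n)}).
\end{equation}
The same holds in $L^2(I_n)$. We first dispose of the linearly unstable waves.

\begin{Proposition}\label{lintonl}
Suppose that there are $m,\varepsilon,\eta$ such that all solutions with \eqref{data} satisfy $\|d(U(t))\|_{\ell^2}\le\eta$ for all $t\geq0$. Then the wave is linearly stable.
\end{Proposition}

\Proof Fix $t\ge0$ and $v\in C_c^\infty$ with $\|v\|_{H^m}=1$. For large integers $k$ and $l$, with $l$ large depending on $k$, let
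\[
 w(t')=\varepsilon k^{-1/2}\sum_{i=1}^k(\ee^{t'\cA}v)(\cdot-ilT).
\]
Then $\|w(0)\|_{H^m}=\varepsilon$. On $[0,t]$ we have $\|w\|_{H^1}\le C$ and $\sup_n\|w\|_{H^1(I_n)}\le Ck^{-1/2}$, with $C$ independent of $k$. The nonlinear terms evaluated at $w$ are thus $O(k^{-1/2})$ in $H^1(\R)$. By Gronwall's lemma, the solution with data $Q+w(0)$ is $Q+w+O(k^{-1/2})$ in $H^1(\R)$.

Now \eqref{tangent} gives $\|\dot d(w(t))\|_{\ell^2}\le\eta+Ck^{-1/2}$. Letting $l\to\infty$ and then $k\to\infty$, we obtain $\|\dot d(\ee^{t\cA}v)\|_{\ell^2}\le\eta/\varepsilon$. \QED

Thus Theorem~\ref{th1} follows from Theorem~\ref{th2}. For the rest of this section the wave is linearly stable, and we fix the triad of Proposition~\ref{triad}.

\subsection{The approximate solution}

Fix $0<\theta<\frac14$ with $2/(1-2\theta)\le2+\delta$. For a large parameter $\tau_0$, put
\[
 \kappa=\tau_0^{-\theta},\qquad\tau(x)=(\tau_0^2+\kappa^2x^2)^{1/2},\qquad s=\tau(x)-t,\qquad\sigma=\tau_0-t .
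\]
We consider times $t\ge0$ for which $\sigma$ is large. Then $\sigma\le s\le\tau$, so
\begin{equation}\label{tau}
 \kappa\le\sigma^{-\theta},\qquad|\tau^{(k)}|\le C_k\kappa^k\tau^{1-k}\le C_k\kappa^ks^{1-k}\quad(k\ge1).
\end{equation}
The triad will have amplitude $1/s$, which would blow up on the nearly flat curve $t=\tau(x)$. Choose $\alpha\neq0$ with $\ii\varsigma\alpha=\bar\gamma\bar\alpha^2$; this is possible since $\gamma\neq0$. Set
\[
 \mathcal V(y,\vartheta)=\alpha\sum_{j=1}^3v_j(y)\ee^{\ii\mm_j\cdot\vartheta}+\text{c.c.}
\]

\begin{Proposition}\label{approx}
There is $e_*\in\R^2$ such that, for every $N\ge2$, there is a function $u_a$ with $u_a(t)-Q\in H^\infty(\R)$ and
\begin{align}
 \big\|u_a-Q-s^{-1}\big(\mathcal V(x,qx-\Omega t)+Ze_*\big)\big\|_{W^{2,\infty}}&\le C_N\sigma^{-1-\theta/2},\label{lead}\\
 \|\mathcal E\|_{W^{1,\infty}}&\le C_N\sigma^{-\theta N},\qquad\mathcal E:=\partial_tu_a+\jj G(u_a).\label{res}
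\end{align}
The constant $C_N$ is independent of $\tau_0$. For each $m$ we have $\|u_a(0)-Q\|_{H^m}=o(\tau_0^{\theta-1/2})$ as $\tau_0\to\infty$.
\end{Proposition}

\Proof \emph{Formal series.} Consider monomials
\[
 s^a(\log s)^b\,\tau^{(k_1)}\cdots\tau^{(k_l)},\qquad a\in\Z,\quad b\ge0,\quad k_i\ge1 .
\]
Such a monomial has \emph{weight} $n=-a+\sum(k_i-1)$ and \emph{degree} $d=\sum k_i$. By \eqref{tau} it is $O(\kappa^ds^{-n}\log^bs)$. Let $\cP_n$ be the space of formal sums of monomials of weight $n$, with finitely many terms of each degree. Both $\partial_t=-\partial_s$ and $\partial_x$ map $\cP_n$ to $\cP_{n+1}$. The first preserves the degree and the second raises it.

For a constant matrix $A$, the operator $s\partial_s+A$ maps the space of functions $s^a\times(\text{polynomial in }\log s)$ onto itself. Solving degree by degree, we obtain the following fact.
\begin{quote}
$(*)$ If $g\in\cP_{n+1}$, and $\mathcal N:\cP_n\to\cP_{n+1}$ is linear and raises the degree, then the system $\partial_tY=s^{-1}AY+\mathcal NY+g$ has a solution in $\cP_n$.
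\end{quote}

\noindent\emph{The ansatz.} We look for
\[
 u=\ee^{\varphi\jj}V(x+\psi,\,qx-\Omega t;\,x,t),\qquad V=Q+\sum_{n\ge1}V_n,\qquad\chi=(\psi,\varphi)=\sum_{n\ge1}\chi_n .
\]
Here $\chi_n(x,t)\in\cP_n$. The term $V_n(y,\vartheta;x,t)$ is an element of $\cP_n$ whose coefficients are smooth and $T$-periodic in $y$, and trigonometric polynomials in $\vartheta$. Eq.~\eqref{ueq} becomes
\begin{equation}\label{formal}
 \jj D_tV+D_x^2V+(\omega-f(|V|^2))V=0,
\end{equation}
where
\[
 D_t=d_t+\partial_t+\psi_t\partial_y+\varphi_t\jj,\qquad
 D_x=\partial_y+p\jj+d_x+\partial_x+\psi_x\partial_y+\varphi_x\jj .
\]
With $\nabla=(\partial_x,\partial_t)$ and $\chi_0=0$, we write
\[
 V_n=\dot Q\,\nabla\chi_{n-1}+Y_n+V_n^\perp,\qquad Y_n=\sum_jA_{j,n}v_j\ee^{\ii\mm_j\cdot\vartheta}+\text{c.c.},\qquad V_n^\perp\perp\ker\cL .
\]
The sum includes $j=4$ if $\mm_4$ exists, but we take $A_{4,1}=0$. We also take $V_1^\perp=0$.

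By \eqref{dotQ}, the part of weight $n\geq2$ of \eqref{formal} is $\cL V_n^\perp=g_n$, where $g_n$ depends only on $V_1,\dots,V_{n-1}$ and $\chi_1,\dots,\chi_{n-2}$. By Proposition~\ref{triad}, it is solvable if and only if $g_n$ is orthogonal to $Z$ and to the functions $v_j\ee^{\ii\mm_j\cdot\vartheta}$. We shall use the identity
\begin{equation}\label{ward}
 \mean\big(G''(v_j,\bar v_j)\cdot z\big)=0\qquad\text{for all }z\in Z .
\end{equation}
To prove it, differentiate the equation $\cL_{\mm_j}v_j=0$ along the symmetry generated by $z$, and take the product with $v_j$.

\smallskip\noindent\emph{Weight two.} Let $\mathcal T=\jj\partial_t+2(\partial_y+p\jj+d_x)\partial_x$. Then $g_2=\mathcal TV_1-\frac12G''(V_1,V_1)$. It is orthogonal to $Z$ by \eqref{ward}, and it has no mode $\mm_4$ by Proposition~\ref{triad} ii). The remaining conditions form the three-wave system
\[
 \ii\varsigma\,\partial_tA_{j,1}+\beta_j\partial_xA_{j,1}=\bar\gamma\,\overline{A_{k,1}}\,\overline{A_{l,1}},\qquad\{j,k,l\}=\{1,2,3\},
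\]
with constants $\beta_j$. In degree zero it is solved by $A_{j,1}=\alpha/s$. The terms of higher degree are found successively from $(*)$, applied to real and imaginary parts.

\smallskip\noindent\emph{Higher weights.} Let $n\ge2$, and suppose that $V_n^\perp$ has been found. The unknowns $Y_n$ and $\chi_{n-1}$ enter $g_{n+1}$ linearly, through
\[
 \mathcal T(Y_n+\dot Q\nabla\chi_{n-1})-G''(V_1,Y_n+\dot Q\nabla\chi_{n-1})+Z\partial_x^2\chi_{n-1}
\]
and through terms bilinear in $\nabla\chi_{n-1}$ and $V_1$.

By \eqref{ward}, orthogonality to $Z$ does not involve $Y_n$. It reads
\begin{equation}\label{chi}
 M_2\,\partial_t^2\chi_{n-1}=\text{(linear terms in $\chi_{n-1}$ with an $x$-derivative)}+\text{(known terms)}.
\end{equation}
By \eqref{dotQ}, $M_2$ is the matrix of the form $-\langle H_0^{-1}SZe,SZe'\rangle$. This is the coefficient of $\Omega^2$ in $\mathcal M(0,\Omega)$, hence that of $c^2$ in $M(c)$, and it is invertible by (b). We solve \eqref{chi} in $\cP_{n-1}$, degree by degree, integrating twice in $s$.

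Since all $\langle Sv_j,v_j\rangle$ are nonzero, the other orthogonality conditions form a system of type $(*)$ for the $A_{j,n}$. Solving it determines $Y_n$, and then $V_{n+1}^\perp$. This completes the induction. For $n=2$, the known term of degree zero in \eqref{chi} is a constant times $s^{-3}$. So we may take the part of degree zero of $\chi_1$ to be $e_*/s$, with no logarithm.

\smallskip\noindent\emph{Truncation.} Define $u_a$ by keeping in $V$ and $\chi$ the terms of weight and degree at most $N$. Apart from a Taylor remainder of $f$ of order $N+1$, the residual of \eqref{formal} is a finite sum of monomials of positive weight whose weight or degree exceeds $N$. This gives \eqref{res}. All terms other than those displayed in \eqref{lead} have weight at least two or positive degree, which gives \eqref{lead}. Finally, for some $b$,
\[
 \|u_a(0)-Q\|_{H^m}\lesssim\|\tau^{-1}\log^b\tau\|_{L^2}\lesssim(\kappa\tau_0)^{-1/2}\log^b\tau_0=o(\tau_0^{\theta-1/2}).
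\]
\mbox{}\QED

\subsection{Control of the error}

Let $\theta N\ge3$. By Proposition~\ref{approx}, there is $\sigma_N$ such that
\begin{equation}\label{uniform}
 \|u_a-Q\|_{W^{2,\infty}}\le C\sigma^{-1},\qquad\|\mathcal E\|_{W^{1,\infty}}\le\sigma^{-2}\qquad\text{for }\sigma\ge\sigma_N,
\end{equation}
with $C$ \emph{independent of $N$} and $\tau_0$. Let $\cA_a=-\jj G'(u_a)$. The group $\ee^{t\cA}$ is unbounded on $L^2$, so $\cA_a-\cA$ cannot be treated as a plain perturbation. We use instead the approximate symmetries of $u_a$.

\begin{Lemma}\label{prop}
There is $\mu>0$, independent of $N$ and $\tau_0$, such that the solutions of $R_t=\cA_aR$ satisfy
\[
 \|R(t)\|_{L^2}\le\sigma(t_0)^\mu\|R(t_0)\|_{L^2}\qquad\text{for }0\le t_0\le t\le\tau_0-\sigma_N,
\]
provided $\sigma_N$ is large enough.
\end{Lemma}

\Proof Let $Z_a(\psi,\varphi)=\psi\,\partial_xu_a+\varphi\,\jj u_a$ and $Y=Z_a-Z$. Then $Y=O(\sigma^{-1})$ in $W^{1,\infty}$. By translation and phase invariance, $(\partial_t-\cA_a)Z_a=(\mathcal E_x,\jj\mathcal E)=O(\sigma^{-2})$.

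The operator $1+YP$ is close to the identity on $L^2$, so we may write $R=(1+YP)v$. With $\chi=Pv$ and $z=v-Z\chi$, we have $v=Z\chi+z$ and $R=Z_a\chi+z$. Now
\[
 (\partial_t-\cA_a)(Z_a\chi)=Z_a\chi_t-\jj\big(2(\partial_x+p\jj)Z_a\,\chi_x+Z_a\chi_{xx}\big)+O(\sigma^{-2}|\chi|).
\]
The same formula holds for $\cA$ and $Z$, without the last term. We subtract the two, and use that $\chi$ is band-limited and $\cA_a-\cA=O(\sigma^{-1})$. With $h=v_t-\cA v$ this gives
\[
 \|h+YPv_t\|_{L^2}\lesssim\sigma^{-1}|v|_*+\sigma^{-2}\|\chi\|_{L^2}.
\]
Since $Pv_t=Ph+P\cA v$, it follows from \eqref{PA} that
\[
 \|h\|_{L^2}\lesssim\sigma^{-1}|v|_*+\sigma^{-2}\|\chi\|_{L^2},\qquad\|\chi_t\|_{L^2}\lesssim|v|_*+\|h\|_{L^2}.
\]

Consider a time interval, starting at $t_1$, on which $\sigma$ decreases from $\sigma_1$ to no less than $\sigma_1/2$. Put $a=|v|_*+\sigma_1^{-1}\|\chi\|_{L^2}$. Duhamel's formula and \eqref{star} give
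\[
 a(t)\le Ca(t_1)+C\sigma_1^{-1}\int_{t_1}^ta .
\]
Hence $a(t)\le C'a(t_1)$. At most $\log_2\sigma(t_0)$ such intervals are needed, and $a\lesssim\|R\|_{L^2}\lesssim\sigma_1a$ on each. The claim follows. \QED

\noindent{\bf Proof of Theorem~\ref{th2}.}
Put $\ell=4\mu+8$, and fix $N$ with $\theta N\ge4\ell$. A large constant $\sigma_*\ge\sigma_N$ will be chosen below, independently of $\tau_0$. Let $\tau_0>\sigma_*^2$, let $u$ be the solution with $u(0)=u_a(0)$, and put $R=u-u_a$. Assume that
\begin{equation}\label{contra}
 \sup_nd_n(u(t))\le2\eta\le1\qquad\text{for }0\le t\le\tau_0-\sigma_* .
\end{equation}
We shall reach a contradiction if $\eta$ is small. Note that \eqref{contra} implies $\sup_n\|R\|_{H^1(I_n)}\le C$.

The residual is not small in $L^2(\R)$ near the final time, because it is spread over a region which grows with $\tau_0$. We therefore measure $R$ on windows adapted to the remaining time. Consider a time interval, starting at $t_1$, on which $\sigma$ decreases from $\sigma_1$ to $\sigma_1^{1/2}\ge\sigma_*$. Set
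\[
 w_y(x)=\big(1+\sigma_1^{-4\ell}(x-y)^2\big)^{-1/2},\qquad a(t)=\sup_{y\in\R}\|w_yR(t)\|_{L^2}.
\]
We claim that
\begin{equation}\label{step}
 a(t_1)\le\sigma_1^{-\ell}\quad\Longrightarrow\quad a(t)\le\sigma_1^{-\ell/2}\ \text{ on the whole interval.}
\end{equation}
Indeed,
\[
 (\partial_t-\cA_a)(w_yR)=-w_y\mathcal E+O(w_y|R|^2)+O\big(\sigma_1^{-2\ell}w_y(|R|+|R_x|)\big).
\]
We have $\|w_y\|_{L^2}\lesssim\sigma_1^\ell$. So the first and last terms are $O(\sigma_1^{-\ell})$ in $L^2$, by \eqref{res} and by the local $H^1$ bound respectively. The same bound and the Gagliardo--Nirenberg inequality give $\|R\|_{L^\infty}\lesssim a^{1/2}$. Lemma~\ref{prop} and Duhamel's formula now yield
\[
 a(t)\le C\sigma_1^{\mu+1}\Big(\sigma_1^{-\ell}+\sup_{[t_1,t]}a^{3/2}\Big).
\]
As long as $a\le\sigma_1^{-\ell/2}$, the right-hand side is at most $C\sigma_1^{-\ell/2-1}$. For large $\sigma_*$, \eqref{step} follows by continuity.

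Replacing $\sigma_1$ by $\sigma_1^{1/2}$ decreases the weight. So the conclusion of \eqref{step} gives its hypothesis on the next interval. We start from $\sigma_1=\tau_0$, where $R=0$, and iterate until $\sigma$ takes a value $\sigma_f\in(\sigma_*,\sigma_*^2]$. At that time $\sup_n\|R\|_{L^2(I_n)}\lesssim\sigma_f^{-\ell}$.

For each $\vartheta\in\T^2$, the function $x\mapsto\mathcal V(x,\vartheta+qx)$ is a sum of six nonzero Bloch eigenfunctions. Their wavenumbers are small and nonzero, and their pairs (wavenumber, frequency) are distinct. So this function is not in $Z$. As the intervals $I_n$ overlap by a period, its restriction to some $I_n$ is not in $Z$. By compactness of $\T^2$, there are $n_0$ and $c_*>0$ such that
\[
 \max_{|n|\le n_0}\dist_{L^2(I_n)}\big(\mathcal V(x,\vartheta+qx),Z\big)\ge c_*\qquad\text{for all }\vartheta .
\]
On these intervals $s=\sigma_f+O(1)$ at the final time. By \eqref{lead} and the $L^2$ version of \eqref{tangent}, we obtain for large $\sigma_*$
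\[
 \max_{|n|\le n_0}d_n(u)\ge c_*\sigma_f^{-1}-C\sigma_f^{-1-\theta/2}\ge\frac{c_*}{2\sigma_*^2}.
\]
This contradicts \eqref{contra} if $\eta<c_*/(4\sigma_*^2)$, a condition which involves neither $\tau_0$ nor $m$.

Given $m$ and a small $\varepsilon$, take $\tau_0=\varepsilon^{-2/(1-2\theta)}\le\varepsilon^{-2-\delta}$. Then $\|u(0)-Q\|_{H^m}=o(\varepsilon)$, and $\sup_nd_n(u(t))>2\eta$ for some $t\le\tau_0$. By continuous dependence, we may replace $u(0)-Q$ by a nearby element of $C_c^\infty$ and keep $\sup_nd_n(u(t))>\eta$. This proves Theorem~\ref{th2}, and with it Theorem~\ref{th1}. \QED

\section{The defocusing case}\label{s5}

In this last section we prove Theorem~\ref{th3}, by returning to the short waves of Section~\ref{s2}. If $f'>0$, the function $y=\rho^2f'$ is positive. It cannot be concave on $(0,\infty)$, since then $f'\gtrsim1/\rho$ near $0$. So $y''>0$ on some interval. By \eqref{factors}, there is an open set of values of $(N_+,N_-)$ where \eqref{five} holds and
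\begin{equation}\label{pos}
 g_{++}>0,\qquad g_{--}>0 .
\end{equation}
The corresponding waves are regular for large $K$. They are nondegenerate local minimizers of the energy at fixed mass and momentum, modulo the two symmetries. By \cite{GSS} they are orbitally stable under co-periodic perturbations. It remains to prove the following.

\begin{Proposition}\label{short}
Under \eqref{five} and \eqref{pos}, the short waves are linearly stable for large $K$, locally uniformly in $(N_+,N_-)$.
\end{Proposition}

\Proof Rescale $x$ so that $T=\pi$. This replaces $f$ by $\beta f$, where $\beta=4/K^2$, and multiplies the speeds by $\sqrt\beta$. The operators $H_\xi$ are analytic in $\beta$ near $0$. At $\beta=0$ we have $H_\xi=-(\partial_x+\ii\xi+\jj)^2-1$. The eigenvalues of $B_\xi$ are then
\[
 \pm\big((\xi+2n+1)^2-1\big),\qquad n\in\Z,
\]
and the energy has the sign of the expression in parentheses.

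For $(\xi,\beta)$ near $(0,0)$, four eigenvalues are near $0$, and $H_\xi$ is uniformly positive on the complementary spectral subspace. Let $\mathcal C(\Omega;\xi,\beta)$ be the monic quartic with these four roots. It is analytic, with real coefficients. For each small $\beta>0$ its roots are $O(\xi)$, by Proposition~\ref{soft}. So the coefficient of $\Omega^{4-i}$ is divisible by $\xi^i$, and $\xi^{-4}\mathcal C(c\xi;\xi,\beta)$ is analytic in $(\xi,\beta)$. At $\beta=0$ it equals
\[
 \big((c-2)^2-\xi^2\big)\big((c+2)^2-\xi^2\big).
\]
It therefore splits into two real quadratic factors, analytic in $(\xi,\beta)$, with roots near $\pm2$. Their discriminants equal $4\xi^2$ for $\beta=0$. For $\xi=0$ they equal $8\beta N_\pm g_{\pm\pm}+O(\beta^2)$, by \eqref{speeds}. So they are of the form
\[
 4\xi^2+\beta\big(8N_\pm g_{\pm\pm}+O(|\xi|+\beta)\big).
\]
By \eqref{pos} they are positive for $|\xi|\le\xi_1$ and small $\beta>0$, with $\xi_1$ independent of $\beta$. Hence the $c_j$ are real, and the four eigenvalues are real and simple for $0<|\xi|\le\xi_1$.

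For $\xi_1\le|\xi|\le1$ and $\beta=0$, the only eigenvalues of negative energy are $\pm|\xi|(2-|\xi|)$. They are simple, because all others have modulus at least $|\xi|(2+|\xi|)$. The form $H_\xi$ is positive on the complementary spectral subspace. These properties persist for small $\beta$, and the two simple eigenvalues remain real by the symmetry of the spectrum.

Now fix $\beta$. For every $\xi$, the space $\ker\Pi_\xi$ splits into at most four simple real eigenspaces and a subspace on which the conserved form $H_\xi$ is coercive in $H^1$. The projections and the coercivity constant are uniform in $\xi$, by compactness. So $\ee^{-\ii tB_\xi}(1-\Pi_\xi)$ is uniformly bounded on $H^1$, and Proposition~\ref{linear} applies. \QED

Since $(N_+,N_-,K)$ are local coordinates on $D$, these waves fill an open set, and Theorem~\ref{th3} is proved.

As an example, the defocusing quintic equation $f(\rho)=\rho^2$ has
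\[
 g=\tfrac13\big(N_+^3+9N_+^2N_-+9N_+N_-^2+N_-^3\big).
\]
Conditions \eqref{five} and \eqref{pos} hold for all $N_+>N_->0$. For each such pair, all sufficiently short waves are thus linearly stable and co-periodically orbitally stable, and yet unstable in the sense of Theorem~\ref{th2}.

\end{document}
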